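\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\let\Re\relax
\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Rb}{\overline{\mathbb{R}}}
\setlist[enumerate]{leftmargin=24pt,itemsep=0pt,topsep=0pt}
\setlist[enumerate,1]{label=(\roman*)}

\title{\bf\Large Finite length and boundary convergence for compositions\\ of isometries of the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jacques and Short proved that all sequences $F_n=f_1\dotsb f_n$ drawn from a finite set of real M\"obius transformations converge on the upper half-plane to boundary points if and only if the identity is not in the closure of the semigroup generated by that set. We show that, for any bounded set, this condition forces much stronger convergence. The sums $\sum\|F_n\|^{-2}$, and so the chordal lengths of the orbits, obey a uniform polynomial bound. Also, each sequence converges on the whole sphere outside a set of Hausdorff dimension less than~$1$. Both exponents are best possible, and the theorem fails for unbounded sets, in three dimensions, and for holomorphic maps of degree two.

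On the way we prove that if neither limit set of a boundedly generated semigroup is the whole circle, then their intersection has dimension less than~$1$. It follows that every finitely-generated subsemigroup of a cocompact Fuchsian group is undistorted.
\end{abstract}

\section{Introduction}

By the Denjoy--Wolff theorem, the iterates of a holomorphic self-map of the disc without fixed points converge to a boundary point. Jacques and Short \cite{JS} found a counterpart for arbitrary compositions of finitely many conformal isometries of the hyperbolic plane. Their theorem is qualitative, and it says nothing about points of the ideal boundary. Our aim is to determine how strong the convergence really is.

Let $\M$ be the group of maps $f(z)=(az+b)/(cz+d)$ with real coefficients and $ad-bc=1$. It acts on the upper half-plane $\HH$, with hyperbolic metric $\rho$, and on the ideal boundary $\Rb$. We write $I$ for the identity and put
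\[
\|f\|^2=a^2+b^2+c^2+d^2=2\cosh\rho(i,f(i)).
\]
A set $\F\subset\M$ is \emph{bounded} if these norms are bounded on it. A \emph{composition sequence} generated by $\F$ has the form $F_n=f_1\dotsb f_n$, with $f_n\in\F$ and $F_0=I$. It is \emph{escaping} if $\|F_n\|\to\infty$, and it \emph{converges ideally} if $F_n(i)$ tends to a point of $\Rb$ in the chordal metric $\chi$. A semigroup $S\subset\M$ is \emph{semidiscrete and inverse free} if $I\notin\overline S$.

For finite $\F$, the equivalence of (i) and (ii) below is the substance of \cite[Theorem~1.3]{JS}. The main point of our first theorem is that (iii), (iv), and (v) can be added.

\begin{theorem}\label{main}
Let $S$ be the semigroup generated by a nonempty bounded set $\F\subset\M$. Then the following conditions on $S$, and on the composition sequences $(F_n)$ generated by $\F$, are equivalent:
\begin{enumerate}
\item $S$ is semidiscrete and inverse free
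\item every $(F_n)$ converges ideally
\item there is a constant $C$ such that $\sum\|F_n\|^{-2}\leq C$ for every $(F_n)$
\item every orbit $(F_n(i))$ is an interpolating sequence for $H^\infty(\HH)$
\item there is a constant $d<1$ such that every $(F_n)$ converges pointwise on $\overline{\mathbb C}$ to a constant, outside a set of Hausdorff dimension at most $d$.
\end{enumerate}
\end{theorem}

Sequences with $\sum\|F_n\|^{-2}<\infty$ are called \emph{rapid-escape sequences} in \cite{JS2}. The closest earlier result to (iii) is \cite[Theorem~1.5]{JS2}, which proves rapid escape when all the maps $f_n$ take one disc into itself and reduce its radius by a definite amount. The semigroups in Theorem~\ref{main} need not contract even a finite union of intervals \cite[Section~7]{JS}. A similar passage from convergence to bounded variation, for convergent matrix products, appears in \cite{VEB}. Short \cite{Sh} bounded the dimension of the set of divergence by the exponent of convergence of $\sum\|F_n\|^{-2s}$. Here that exponent can equal $1$, so (v) needs a different argument.

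The constant in (iii) depends only on the size of the generators and the distance from $S$ to $I$. In particular, it does not depend on the number of generators.

\begin{theorem}\label{length}
There is an absolute constant $A$ with the following property. Let $K\geq2$, and suppose that $\|f\|\leq K$ for $f\in\F$ and $\rho(i,s(i))\geq1/K$ for $s\in S$. Then, for every composition sequence generated by $\F$ and every $z\in\HH$,
\[
\sum_{n\geq0}e^{-\rho(z,F_n(i))}\leq K^A\quad\text{and}\quad\sum_{n\geq0}\chi(F_n(i),F_{n+1}(i))\leq K^A.
\]
\end{theorem}

Statement (v) comes from a theorem about limit sets. Put $S^1=S\cup\{I\}$ and
\[
P=\{s(i):s\in S^1\},\qquad Q=\{s^{-1}(i):s\in S^1\}.
\]
The \emph{forward} and \emph{backward limit sets} of $S$ are $\Lambda^+=\overline P\cap\Rb$ and $\Lambda^-=\overline Q\cap\Rb$.

\begin{theorem}\label{dim}
Let $S$ be any semigroup generated by a bounded set, and suppose that neither $\Lambda^+$ nor $\Lambda^-$ equals $\Rb$. Let $E_r$ be the set of points of $\Rb$ within chordal distance $r$ of both $P$ and $Q$. Then there are constants $c,C>0$ such that $E_r$ has length at most $Cr^c$ for all $r>0$. In particular, $\Lambda^+\cap\Lambda^-$ has upper box dimension less than $1$.
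\end{theorem}

For finitely-generated Fuchsian groups this recovers Beardon's theorem \cite{Be1} that a limit set other than $\Rb$ has dimension less than $1$. For finitely-generated nonelementary semidiscrete semigroups that are not groups, it was known that $\Lambda^-\not\subset\Lambda^+$ \cite[Theorem~15.2]{JS}, and that $\Lambda^-$ misses the interior of $\Lambda^+$ \cite[Section~3]{Ch}.

Theorem~\ref{dim} also has an algebraic consequence. Distortion and membership for particular families of submonoids of surface groups were studied in \cite{FG}.

\begin{corollary}\label{undistorted}
Let $S$ be generated by a finite subset $\F$ of a cocompact Fuchsian group. There is a constant $C$ such that each $s\in S$ is a product of at most $C(1+\rho(i,s(i)))$ elements of $\F$. Hence each finitely-generated submonoid of a closed orientable surface group of genus at least two has decidable membership problem.
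\end{corollary}

Our last theorem shows that the exponents in Theorem~\ref{main} are optimal, and that even the implication from (i) to (ii) has no extension in three natural directions.

\begin{theorem}\label{sharp}\leavevmode
\begin{enumerate}
\item If $\varphi\geq0$ and $\varphi(t)/t\to\infty$ as $t\to0$, then $\sum\varphi(\|F_n\|^{-2})=\infty$ for some composition sequence generated by $\{z+1,z/2\}$.
\item For each $d<1$, some finitely-generated semidiscrete inverse-free semigroup has a composition sequence that diverges on a set of Hausdorff dimension greater than $d$.
\item If $K_n\to\infty$, then some semidiscrete inverse-free semigroup contains maps $f_n$, with $\|f_n\|\leq K_n$ for large $n$, such that $(f_1\dotsb f_n)$ does not converge ideally.
\item There are three elements of a lattice in $\mathrm{PSL}(2,\mathbb C)$ whose composition sequences all escape in hyperbolic $3$-space, but do not all converge ideally.
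\item For the holomorphic self-maps $2z$ and $z(z+2)/(4z+4)$ of $\HH$, every orbit $(F_n(i))$ eventually leaves each compact subset of $\HH$, but not every orbit converges.
\end{enumerate}
\end{theorem}

\section{Orbits and half-planes}\label{prelim}

We use both $\HH$ and the unit disc $\D$, whose boundary is $\T$. The base point $o$ that defines $P$ and $Q$ is $i$ in the first model and $0$ in the second. Euclidean distance is denoted by $\dist$, and half-planes are hyperbolic half-planes. We often use the inclusions
\[
s(P)\subset P\quad\text{and}\quad Q\subset s(Q),\qquad s\in S^1.
\]
In the disc model, a direct calculation gives
\begin{equation}\label{basic}
|s(\xi)-s(0)|\leq\frac{2(1-|s(0)|)}{|\xi-s^{-1}(0)|},\qquad s\in\M,\ |\xi|\leq1.
\end{equation}

In Sections~\ref{prelim} to~\ref{interval} we assume the hypotheses of Theorem~\ref{length}, and we write $X\preceq Y$ if $X\leq K^AY$ for some absolute constant $A$. Put $M=2\log K$. Each generator moves $o$ by at most $M$ and is $e^M$-bi-Lipschitz on $\overline\D$. The semigroup $S$ has no elliptic elements, and $S^{-1}$ satisfies the same hypotheses as $S$. A \emph{chain} is a finite sequence $(x_k)$ in $\M$ with $x_j^{-1}x_k\in S$ for $j<k$. The points $x_k(o)$ of a chain are at least $1/K$ apart, so a hyperbolic disc of radius $1$ contains $\preceq1$ of them.

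Suppose that a half-plane $\Pi$ is within distance $O(\log K)$ of $z\in\D$. Then there are $L\preceq1$ and $\zeta\in\T$ such that
\begin{equation}\label{hole}
|\zeta-z|\leq L(1-|z|)\quad\text{and}\quad\{w\in\D:|w-\zeta|<(1-|z|)/L\}\subset\Pi.
\end{equation}
The same holds in $\HH$ with $\Im z$ in place of $1-|z|$. Indeed, this is clear, with an absolute constant, for a half-plane whose edge passes through $z$, and moving $z$ a distance $t$ changes $L$ by a factor $e^{O(t)}$.

\begin{lemma}\label{cover}
Let $(z_k)$ be a finite sequence in $\D$ with $\preceq1$ terms in each hyperbolic disc of radius $1$. Suppose that for each $m$ there is a half-plane $\Pi_m$ within distance $O(\log K)$ of $z_m$ such that $\sum_{z_k\in\Pi_m}e^{-\rho(z_m,z_k)}\preceq1$. Then $\sum_ke^{-\rho(z,z_k)}\preceq1$ for every $z\in\D$.
\end{lemma}
\begin{proof}
We may take $z=0$, and must then bound the sum of the numbers $r_k=1-|z_k|$. Choose $\zeta_m$ by \eqref{hole}, and let $D_m$ be the Euclidean disc with centre $\zeta_m$ and radius $r_m/4L$. Select disjoint discs greedily, in order of decreasing radius. The selected indices satisfy $\sum r_m\preceq1$, and each $k$ can be assigned to a selected $m$ such that $r_k\leq r_m$ and $D_k$ meets $D_m$.

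For such $k$ and $m$ we have $|z_k-z_m|\leq3Lr_m$, so
\[
e^{\rho(z_m,z_k)}\leq2+\frac{4|z_k-z_m|^2}{r_kr_m}\leq38L^2\frac{r_m}{r_k}.
\]
If $r_k<r_m/2L^2$, then $z_k\in\Pi_m$, so these $r_k$ have sum $\preceq r_m$. The other points assigned to $m$ lie within distance $O(\log K)$ of $z_m$, so there are $\preceq1$ of them. Summing over the selected $m$ completes the proof.
\end{proof}

\section{Semigroups with no invariant interval}

An \emph{invariant interval} is a closed arc of the ideal boundary, neither a point nor the whole circle, that each element of $S$ maps into itself. We call $S$ \emph{elementary} if it has a finite orbit in $\overline\D$. In this section $S$ is nonelementary and has no invariant interval. Then the same is true of $S^{-1}$.

The set $\Lambda^+$ is nonempty and forward invariant, so it is infinite. It is also perfect. To see this, suppose that $s_n(0)\to a\in\T$ and $s_n^{-1}(0)\to b$. By \eqref{basic}, two points of $\Lambda^+\setminus\{b\}$ have distinct images under $s_n$ that both tend to $a$.

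The horodisc in the next proof is the one that underlies \cite[Theorem~6.5 and Corollary~6.6]{JS}.

\begin{lemma}\label{gap}
Some half-plane within distance $2M$ of $0$ is disjoint from $P$. The same holds for $Q$.
\end{lemma}
\begin{proof}
Chains in a bounded set $B\subset\M$ have bounded length. So if $B$ is nonempty, then it has a \emph{last} element, meaning an element $g$ with $gS\cap B=\varnothing$. Apply this to $B=\{g:\rho(0,g(0))\leq R\}$ and put $w=g^{-1}(0)$. Then $\rho(0,w)>R-M$, and the open disc about $w$ of radius $\rho(0,w)$ misses $P$. Letting $R\to\infty$, we obtain an open horodisc $H$ that misses $P$. Some generator $f$ moves its base point $\xi$, and $f^{-1}(H)$ misses $P$ too.

For a geodesic $\gamma$, put $B_\gamma=\{s\in S^1:\rho(s(0),\gamma)\leq M\}$. If $B_\gamma$ is empty, then $P$ lies on one side of $\gamma$. Suppose that $B_\gamma$ is nonempty and bounded. Let $s$ be a last element, and put $t=sf$. No point of $t(P)$ is within distance $M$ of $\gamma$, so $t(P)$ misses one of the half-planes $\Pi$ bounded by $\gamma$. Then $t^{-1}(\Pi)$ misses $P$ and is within distance $2M$ of $0$.

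The two horodiscs show that $B_\gamma$ is bounded for the geodesic from $\xi$ to $f^{-1}(\xi)$. Whether or not it is empty, we deduce that $\Lambda^+\neq\T$. As $\Lambda^+$ is not an interval, $\T\setminus\Lambda^+$ has at least two components. For a geodesic that joins two of them, $B_\gamma$ is nonempty and bounded. This proves the lemma for $P$, and we apply it to $S^{-1}$ for $Q$.
\end{proof}

\begin{lemma}\label{four}
There are points $q_1,q_2$ that divide $\T$ into open arcs $A_1,A_2$, both meeting $\Lambda^+$, and there are points $p_j\in A_j$ and a number $\delta\succeq1$, such that
\[
\dist(q_j,P)\geq\delta\quad\text{and}\quad\dist(p_j,Q\cup\{q_1,q_2\})\geq\delta,\qquad j=1,2.
\]
\end{lemma}
\begin{proof}
Lemma~\ref{gap} gives $q_1,p\in\T$ with $\dist(q_1,P)\succeq1$ and $\dist(p,Q)\succeq1$. Let $G$ be the component of $\T\setminus\Lambda^+$ that contains $q_1$. Since $\T\setminus G$ is not invariant, there is a generator whose inverse maps $G$ into a different component. Let $q_2$ be the image of $q_1$. Then both arcs $A_j$ meet $\Lambda^+$. By the Lipschitz bound, there is $\delta\succeq1$ such that $q_1$ and $q_2$ are at least $\delta$ from $P$, while $p$ and all the points $f(p)$, $f\in\F$, are at least $\delta$ from $Q$.

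Suppose that $p\in\overline{A_1}$, say. By \eqref{basic}, $s(p)\in A_2$ for some $s\in S$. So there are $t\in S^1$ and $f\in\F$ with $t(p)\in\overline{A_1}$ and $tf(p)\in A_2$. Both points lie within $2(1-|t(0)|)/\delta$ of $t(0)$, and therefore so does $q_1$ or $q_2$. Hence $1-|t(0)|\geq\delta^2/2$. The map $t^{-1}$ thus has Lipschitz constant $\preceq1$, and it takes $Q$ into itself, so $t(p)$ and $tf(p)$ are at distance $\succeq1$ from $Q$. Each $A_j$ has length at least $2\delta$. We obtain $p_1$ and $p_2$ by moving these two points slightly and reducing $\delta$.
\end{proof}

Call $s\in S^1$ \emph{wide} if $s(\Lambda^+)$ meets both $A_1$ and $A_2$.

\begin{lemma}\label{wide}
If $(x_k)$ is a chain of wide elements, then $\sum_ke^{-\rho(0,x_k(0))}\preceq1$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{cover} to the points $y_k=x_k^{-1}(0)\in Q$, noting that $\rho(0,y_k)=\rho(0,x_k(0))$.

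Let $\gamma$ be the geodesic from $q_1$ to $q_2$. The set $x_k(P)$ has points on both sides of $\gamma$, so it has a point $u$ within distance $M$ of $\gamma$. This gives $\dist(u,\{q_1,q_2\})\preceq1-|u|$. As $u\in P$, we deduce that $1-|u|\succeq1$. Therefore $y_k$ is within distance $O(\log K)$ of $x_k^{-1}(u)=t(0)$, where $t\in S^1$. Let $\Pi$ be the half-plane of Lemma~\ref{gap} that misses $Q$. Then $t(\Pi)$ is within distance $O(\log K)$ of $y_k$, and it contains none of the points $y_j$, because $Q\subset t(Q)$.

It remains to count the points $y_k$ in a disc of radius $1$. Let $j<k$. The map $h=x_kx_j^{-1}$ is not the identity, and it takes $Z=x_j(\Lambda^+)$ into itself. For $l=1,2$, let $J_l$ be the smallest closed subarc of $A_l$ that contains $Z\cap A_l$. These arcs are not points, as $Z$ is perfect, and they are at least $\delta$ from $q_1$ and $q_2$. If $h$ moved every point of $\T$ by less than $\delta$, then it would map each $J_l$ into itself. Each arc would then contain a nonrepelling fixed point of $h$, which is impossible. Hence
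\[
\sup_{\T}|x_j-x_k|=\sup_{\T}|h-I|\geq\delta.
\]
Consequently, the maps $x_kx_m^{-1}$ with $\rho(y_k,y_m)\leq2$ are $\delta$-separated in the uniform metric. They lie in the fixed compact set $\{g:\rho(0,g(0))\leq2\}$, so there are $O(\delta^{-3})$ of them.
\end{proof}

\begin{theorem}\label{caseone}
If $S$ is nonelementary and has no invariant interval, then $\sum_ke^{-\rho(z,x_k(0))}\preceq1$ for every chain $(x_k)$ and every $z\in\D$.
\end{theorem}
\begin{proof}
We find the half-planes required by Lemma~\ref{cover}. Fix $m$, and translate the chain so that $x_m=I$. For $k\leq m$ we have $x_k(0)\in Q$, so $x_k(0)$ is at least $\delta$ from $p_1$ and $p_2$. For $k\geq m$ the sets $x_k(\Lambda^+)$ decrease. So those for which $x_k$ is not wide all lie in the same arc, say $A_1$.

Consider such an index $k$. As $\Lambda^+$ has diameter at least $\delta$, it has a point $\xi$ at least $\delta/2$ from $x_k^{-1}(0)$. By \eqref{basic},
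\[
\delta\leq|p_2-x_k(\xi)|\leq(1+4/\delta)|p_2-x_k(0)|.
\]
Thus there is a Euclidean disc about $p_2$, of radius $\succeq1$, that contains $x_k(0)$ only if $k>m$ and $x_k$ is wide. This disc contains a half-plane within distance $O(\log K)$ of $0$, and Lemma~\ref{wide} bounds the sum over that half-plane.
\end{proof}

\section{Semigroups with an invariant interval}\label{interval}

We now work in $\HH$, and identify each map with one of its two matrices. Let $(h_t)$ be either of the one-parameter groups $z\mapsto e^tz$ and $z\mapsto z/(tz+1)$.

\begin{lemma}\label{opposite}
Suppose that $f,g\in\F$ satisfy $\|f-h_a\|\leq\eta$ and $\|g-h_{-b}\|\leq\eta$, where $a,b\geq0$. Then $\eta\succeq1$.
\end{lemma}
\begin{proof}
Assume that $\eta\leq1$, and put $T=\max(a,b)$. Then $T\preceq1$, and $\|h_t\|\preceq1$ for $|t|\leq2T$. Let $t_0=0$. If $t_{j-1}\leq0$, put $t_j=t_{j-1}+a$ and $g_j=f$; otherwise put $t_j=t_{j-1}-b$ and $g_j=g$. As $|t_j|\leq T$, there are $m<n\preceq1$ with $|t_n-t_m|\leq1/2K$. Replace the factors of $s=g_{m+1}\dotsb g_n$ one at a time, from the right, by $h_a$ or $h_{-b}$. Each replacement is made at a point $h_{t_n-t_j}(i)$, so it moves the image of $i$ by $\preceq\eta$. Since $\rho(i,h_t(i))\leq|t|$, we obtain $1/K\leq\rho(i,s(i))\leq1/2K+K^{O(1)}\eta$.
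\end{proof}

\begin{lemma}\label{arc}
If $S$ is elementary or has an invariant interval, then it has an invariant interval whose end points are at chordal distance $\succeq1$.
\end{lemma}
\begin{proof}
Suppose that $S$ is elementary. Having no elliptic elements, it fixes a boundary point, say $\infty$. Suppose too that $S$ contains maps $f(z)=a(z-\beta)+\beta$ and $g(z)=c(z-\alpha)+\alpha$ with $c<1<a$. As in \cite[Lemma~10.4]{JS}, letting $m,n\to\infty$ with $c^na^m\to1$ gives $g^nf^m\to z+\alpha-\beta$. All translations in $\overline S$ have the same direction, since $I\notin\overline S$. If they are positive, say, then $\beta<\alpha$ for all such pairs, and $[t,+\infty]$ is invariant whenever $\sup\beta\leq t\leq\inf\alpha$.

So in every case, after rotating about $i$ and perhaps passing to $S^{-1}$, we may assume that $S$ maps $[-\beta,\beta]$ into itself, where $0\leq\beta\leq1$, and that each generator has a nonrepelling fixed point there. Let $\delta=K^{-A}$, for a large absolute constant $A$. If $\beta\geq\delta$ we are done. Otherwise no generator has a pole in $[-\delta,\delta]$. We are again done if $[-\beta,\delta]$ or $[-\delta,\beta]$ is invariant. If neither is, then there are generators with $f(\delta)>\delta$ and $g(-\delta)<-\delta$.

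Let $\xi$ be the nonrepelling fixed point of $f$, and write $f(\xi+z)=\xi+\lambda z/(tz+1)$, where $\lambda\leq1$ and $|t|\preceq1$. The inequality $f(\delta)>\delta$ says that $\lambda>1+t(\delta-\xi)$. Hence $t<0$ and $1-\lambda<2\delta|t|$, so $\|f-h_t\|\preceq\delta$. In the same way $\|g-h_{t'}\|\preceq\delta$ for some $t'>0$. For large $A$ this contradicts Lemma~\ref{opposite}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{length}}]
Since $\chi(F_n(i),F_{n+1}(i))\preceq e^{-\rho(i,F_n(i))}$, we need only prove the first inequality. By Theorem~\ref{caseone} and Lemma~\ref{arc}, we may assume that $[0,+\infty]$ is invariant, after conjugating by a map of norm $\preceq1$. The hypotheses survive with a power of $K$ in place of $K$, because $\log\sinh\frac12\rho(w,s(w))$ is a $1$-Lipschitz function of $w$ when $s$ is parabolic or hyperbolic \cite[Theorem~7.35.1]{Be2}.

Each generator now has nonnegative entries $a,b,c,d$, and $a,d\geq1/K$. Call it \emph{nearly diagonal} if $b+c\leq\eta$. By Lemma~\ref{opposite} and the bound $\rho(i,f(i))\geq1/K$, we can choose $\eta\succeq1$ so that, for nearly diagonal generators, $c+d-a-b$ has constant sign and modulus $\succeq1$.

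Let $G_n=gF_n$, where $g\in\M$ takes $z$ to $i$. We must bound $\sum\|G_n\|^{-2}$. Let $\alpha_n<\mu_n<\beta_n$ be the polar angles of the images under $G_n$ of the vectors $(1,0)$, $(1,1)$, and $(0,1)$. The intervals $[\alpha_n,\beta_n]$ are nested, and shorter than $\pi$. The sine of the angle from $G_nv$ to $G_nv'$ is
\begin{equation}\label{sine}
\frac{\det(v,v')}{|G_nv|\,|G_nv'|}.
\end{equation}
If $f_{n+1}$ is not nearly diagonal, it follows that $\beta_n-\alpha_n$ decreases by at least $\eta/(K\|G_n\|^2)$. So these steps contribute $\preceq1$ to the sum.

Consider next the final range of indices, for which $\beta_n-\alpha_n\leq\pi/2$. Here $|G_nv|\geq\min(v_1,v_2)\|G_n\|$ for positive vectors $v$, so $|\mu_{n+1}-\mu_n|\preceq\|G_n\|^{-2}$ by \eqref{sine}. The steps that are not nearly diagonal therefore move $\mu_n$ a total distance $\preceq1$. Each of the others moves it by $\succeq\|G_n\|^{-2}$, always in the same direction. As $\mu_n$ stays in an interval of length $\pi$, these steps also contribute $\preceq1$.

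Finally, let $R(z)=-1/z$. Then $G_{n-1}R=G_nRf_n^{\mathsf T}$, and the angle between the columns of $G_nR$ is $\pi-(\beta_n-\alpha_n)$. The transposed generators are nonnegative and generate $R^{-1}S^{-1}R$. So the same argument, run backwards, applies to each finite part of the initial range, for which $\beta_n-\alpha_n>\pi/2$.
\end{proof}

\section{The intersection of the limit sets}\label{intersection}

In this section we assume only the hypotheses of Theorem~\ref{dim}. The idea is that each point of $P$ or $Q$ lies next to a gap in $\Lambda^+\cap\Lambda^-$. Gaps can be scarce only where both orbits run nearly parallel to the boundary, and we shall show that such motion is essentially periodic.

We work in $\HH$, and freely conjugate by isometries, carrying the base point $o$ along; this does not affect any constants. A \emph{forward path} is a finite string of consecutive terms of an orbit $(F_n(o))$. A \emph{backward path} is defined in the same way from $\F^{-1}$. A finite sequence \emph{crosses} $[a,b]$ if one of its ends has real part at most $a$ and the other has real part at least $b$. There is a constant $L\geq2$ for which the following statements hold.
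\begin{enumerate}[label=(\alph*)]
\item Consecutive points $z,z'$ of a path satisfy $|z-z'|\leq L\min(\Im z,\Im z')$. So when a path passes the line $\Re z=t$, the points on either side satisfy $|z-t|\leq2L\Im z$. We say that a point with this property is \emph{above} $t$.
\item For each $u\in P$ there is a real $\zeta$ with $|\zeta-u|\leq L\Im u$ and $\dist(\zeta,Q)\geq\Im u/L$. The same holds with $P$ and $Q$ interchanged.
\item Given a compact interval $J\subset\mathbb R$ and $D\geq0$, there is $\kappa>0$ such that, whenever $x\in\M$ and $\rho(x(o),i)\leq D$, some $\zeta\in J$ satisfies $\dist(\zeta,x(P))+\dist(\zeta,x(Q))\geq\kappa$.
\end{enumerate}
Statement (a) holds because $\F$ is bounded. For (b), fix a half-plane $\Pi$ that misses $Q$; if $u=s(o)$, then $s(\Pi)$ misses $Q$, and \eqref{hole} applies. If (c) failed, then by compactness $\Lambda^+\cap\Lambda^-$ would contain an open arc $U$. Choose $s_n\in S$ such that $s_n^{-1}(o)$ tends to a point of $U$. By \eqref{basic}, the complement of $s_n(U)$ has diameter tending to $0$. So $\Lambda^+=\Rb$, which is false.

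Let $V(\eta)$ be the sector $\{z\in\HH:\Im z\leq\eta\Re z\}$. If $\eta$ is small and a path in $V(\eta)$ crosses $[a,b]$, then it comes within $4L\eta t$ of each $t\in[a,b]$. The next lemma also holds with $P$ and $Q$ interchanged, and for translated or reflected sectors.

\begin{lemma}\label{trap}
Given $C$, let $\delta$ be sufficiently small, and suppose that $\dist(t,Q)\leq\delta t$ for $t\in[a/2,2b]$, where $a\geq0$. Consider a sequence in $P$, with steps of hyperbolic length at most $C$, that starts in $V(1/2L)$. Then it lies in $V(2L\delta)$ for as long as its real part remains in $[a,b]$.
\end{lemma}
\begin{proof}
If $u\in P\cap V(1/2L)$ and $\Re u\in[a,b]$, then (b) gives $\Im u/L\leq\delta\zeta\leq2\delta\Re u$. For small $\delta$, it follows that the next term is again in $V(1/2L)$.
\end{proof}

\begin{lemma}\label{periodic}
There are constants $C$ and $\eta_0$ with the following property. Let $\eta\leq\eta_0$ and $T\geq6$. Suppose that $V(\eta)$ contains a forward path that crosses $[1,6]$ from left to right, and a backward path that crosses $[1,T]$. Then there are $h\in\M$ and points $z,h(z),\dots,h^n(z)$ of $P\cap V(C\eta)$, with increasing real parts, such that $\rho(z,h(z))\leq C$, $2\leq\Re z\leq3$, and $\Re h^n(z)\geq T/2$.
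\end{lemma}
\begin{proof}
We choose $\sigma$, $\tau$, and $\eta_0$ in that order, each sufficiently small. Constants implied by $O$ depend only on $L$. The letter $C$ denotes constants, not always the same, that may depend on $\F$ and $\sigma$, but not on $\tau$ or $\eta$.

\emph{Step 1: peaks.} Stop the forward path when its real part first reaches $6$, so that its heights are $O(\eta)$. Call one of its points a \emph{record} if it lies strictly to the right of all earlier points. Define the $\sigma$-Lipschitz function
\[
g(t)=\max\{\Im z-\sigma|t-\Re z|:z\text{ is a record}\}.
\]
A \emph{peak} is a record on the graph of $g$. Any record that attains the maximum for some $t$ is a peak.

For $1<t<6$, the first point $u$ of the forward path with $\Re u\geq t$ is a record above $t$. Hence $g(t)\geq\frac12\Im u$, and
\begin{equation}\label{forward}
|u-t|\leq4Lg(t).
\end{equation}
Next let $u$ be any point of the backward path above $t$. Then $\Im u\leq2\eta t$. If $2\leq t\leq5$, then (b) and \eqref{forward} give $\Im u/L\leq4L(g(t)+3L\sigma\Im u)$. Therefore
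\begin{equation}\label{backward}
|u-t|=O(g(t))\quad(2\leq t\leq5),\qquad|u-t|=O(\eta t)\quad(5\leq t\leq T).
\end{equation}

Let $z=x(o)$ be a peak with $2\leq\Re z\leq3$, where $x$ is the corresponding term of the composition sequence. The rest of the forward path lies in $x(P)$, and $Q\subset x(Q)$. So (c), \eqref{forward}, and \eqref{backward} give a real $\zeta$ with
\[
3\Im z\leq\sigma(\zeta-\Re z)\leq4\Im z\quad\text{and}\quad g(\zeta)\geq\Im z/C.
\]
Choose a peak $z'$ that attains $g(\zeta)$, and call it the \emph{successor} of $z$. We have $\sigma|\zeta-\Re z'|\leq\Im z'\leq\Im z+\sigma|\Re z'-\Re z|$, and so
\begin{equation}\label{successor}
\Im z'\geq\Im z/C\quad\text{and}\quad\Im z\leq\sigma(\Re z'-\Re z)\leq4\Im z+\Im z'.
\end{equation}

\emph{Step 2: rounds.} Let $N=\lceil\pi/\sigma\rceil$. Given a peak $v$, the function $g(t)-\tau t$ attains its maximum on $[\Re v,\infty)$ at the real part of a peak $w$. Thus
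\begin{equation}\label{ceiling}
g(t)\leq\Phi(t):=\Im w+\tau(t-\Re w),\qquad t\geq\Re w.
\end{equation}
The \emph{round} led by $w$ consists of $w$ and the $N$ peaks obtained from it by taking successors. By \eqref{successor} and \eqref{ceiling}, their heights lie between $\Im w/C$ and $2\Im w$, provided that $\tau\leq\sigma/10N$. So a round has hyperbolic diameter at most $C$.

Form $N\lceil4\sigma/\tau\rceil$ rounds. For the first, let $v$ be a peak that attains $g(5/2)$. For each later one, let $v$ be the successor of the last peak of the previous round. All heights are $O(\eta)$, so for small $\eta_0$ all the chosen peaks have real parts in $[9/4,11/4]$.

Give the peak $z=x(o)$ the angle $\theta(z)=\frac12\arg x'(o)\in\mathbb R/\pi\mathbb Z$. Let $z=x(o)$ and $z'=y(o)$ be any two chosen peaks, with $z$ the earlier. Put $h=yx^{-1}$ and $\phi=\theta(z')-\theta(z)$. Then $h(z)=z'$, and $h$ maps $x(P)$ into itself. For real $t$, let $\omega_z(t)=\arg(t-z)\in(-\pi,0)$. The identity
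\[
\frac{h(t)-z'}{h(t)-\overline{z'}}=e^{2i\phi}\,\frac{t-z}{t-\overline z}
\]
shows that $\omega_{z'}(h(t))\equiv\omega_z(t)+\phi\pmod\pi$.

\emph{Step 3: if $|\phi|\leq\sigma$, then $h$ has no fixed point in $[\Re z',T)$.} Put $\ell=\Re z'-\Re z$. Then $\Im z\leq\sigma\ell$ by \eqref{successor}, so $\Im z'\leq2\sigma\ell$. Suppose that $\alpha$ is the least fixed point in $[\Re z',T)$. As $\omega_z(\alpha)\geq-\sigma$ and $\omega_{z'}(\alpha)\geq-\pi/2$, we have $\omega_{z'}(\alpha)=\omega_z(\alpha)+\phi\geq-2\sigma$. Hence $\alpha-\Re z'\geq\Im z'/3\sigma$.

Let $a=\Re z-\Im z/4\sigma$. Then $\omega_z(a)+\phi>-\pi+2\sigma\geq\omega_{z'}(\Re z)$, so $h$ maps $[a,\alpha]$ into $[\Re z,\alpha]$. Moreover $|h(\Re z)-\Re z'|\leq2\sigma\Im z'$ and $h(\Re z+\ell/2)>\Re z'$. Thus $h$ has no fixed point in $[\Re z,\alpha)$, and the forward images of $J=[\Re z,h(\Re z)]$ cover this interval. For $t\in J$ we have
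\[
g(t)\leq\min(\Im z+\sigma|t-\Re z|,\ \Im z'+\sigma|t-\Re z'|)\leq4\sigma\min(t-a,\alpha-t).
\]
By \eqref{forward}, the point $t$ is within distance $O(\sigma)$ of $x(P)$ in the hyperbolic metric of the disc with diameter $[a,\alpha]$. As $h$ maps this disc into itself, the Schwarz--Pick lemma gives
\[
\dist(t,P)=O(\sigma(\alpha-t)),\qquad\Re z\leq t\leq\alpha.
\]
Let $m$ be the midpoint of $[\Re z,\alpha]$. Traverse the backward path from its left end, and let $u$ be the point that follows its last visit to $\{\Re<m\}$. By \eqref{backward}, $|u-m|=O(\sigma(\alpha-m))$. Lemma~\ref{trap} now confines the rest of the backward path to a sector on the left of $\alpha$. This is impossible, since that path reaches $T$.

\emph{Step 4: some round contains a pair with $|\phi|\leq\tau$.} If $|\phi|\leq\sigma$, then $\omega_z(t)+\phi-\omega_{z'}(t)$ is positive at $t=\Re z'$, and by Step~3 it is still positive at $t=4$. Hence $\phi\geq-O(\eta)\geq-\tau/2$. Divide $\mathbb R/\pi\mathbb Z$ into $N$ equal arcs. Each round has two peaks with angles in the same arc, and one arc serves at least $4\sigma/\tau$ rounds. If all these pairs had $\phi>\tau$, then along the successive pairs the angle would advance by at least $2\sigma$ within that arc. This is impossible. We fix a pair $z,z'$ with $|\phi|\leq\tau$, and let $w$ be the leader of its round.

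\emph{Step 5: the orbit of $h$.} The points $z_k=h^k(z)$ lie in $P$, and $\rho(z_k,z_{k+1})\leq C$. If $u\in P\cap V(1/10L)$ and $\Re w\leq\Re u\leq T/2$, then (b), \eqref{backward}, and \eqref{ceiling} give $\Im u=O(\Phi(\Re u)+\sigma\Im u)$. That is,
\begin{equation}\label{low}
\Im u=O(\Phi(\Re u)).
\end{equation}
Put $e_k=z_{k+1}-z_k$. We claim that $z_k$ satisfies \eqref{low} and $|\arg e_k|<1/4$, until $\Re z_k$ exceeds $T/2$. This holds for $k=0$, as $|\arg e_0|\leq\sigma$. Assume it for $k$. Then $z_{k+1}$ lies to the right of $z_k$ and in $V(C\tau)$, so \eqref{low} applies to it. It remains to bound $\arg e_{k+1}$. If $\phi=0$, then $h$ is affine and $\arg e_{k+1}=\arg e_k$.

Otherwise the orbit lies on an invariant Euclidean circle, of radius $R$ say, and $|e_k|=2R|\sin\phi_k|$, where $2\phi_k=\arg h'(z_k)$. Taking $k=0$ gives $\Im w\leq C\tau R$. Hence $\Phi(\Re z_k)\leq C\tau R$, so $z_k$, $z_{k+1}$, and $z_{k+2}$ have heights at most $C\tau R$. The tangent at $z_0$ has inclination at most $2\sigma$. Therefore these points lie near the same one of the top and bottom of the circle as $z_0$, and the chord $e_{k+1}$ has inclination less than $1/4$. To see that it points to the right, let $\xi$ be the pole of $h$. Then
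\[
\frac{e_{k+1}}{e_k}=h'(z_k)\frac{z_k-\xi}{z_{k+1}-\xi},\qquad\frac{\Im z_k}{|z_k-\xi|}=|\sin\phi_k|\leq C\tau,
\]
so $|\arg(e_{k+1}/e_k)|\leq C\tau$. This proves the claim.

If $\Re z_k$ never exceeded $T/2$, then $(z_k)$ would converge to a real fixed point of $h$, contrary to Step~3. So it does exceed $T/2$. Up to that point the orbit lies in $V(C\eta)$, by Lemma~\ref{trap}.
\end{proof}

Now fix $\eta$, sufficiently small in terms of the constants of Lemma~\ref{periodic}. The two \emph{sectors at} a real point $p$ are $p+V(\eta)$ and its reflection in the line $\Re z=p$. Say that $p$ is \emph{$(\varepsilon,D)$-flat} if there are a forward path and a backward path such that
\begin{enumerate}
\item each lies in one sector at $p$, and runs from $\{|\Re z-p|\geq1\}$ to $\{|\Re z-p|\leq\varepsilon\}$
\item one of them is preceded, in its orbit, by a point within hyperbolic distance $D$ of $p+i$.
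\end{enumerate}

\begin{lemma}\label{flat}
For each $D$ there is a constant $C_D$ such that, for $0<\varepsilon<1$, the $(\varepsilon,D)$-flat points in any unit interval can be covered by $C_D$ intervals of length $\sqrt\varepsilon$.
\end{lemma}
\begin{proof}
There are eight types of flat point, according to the two sectors used and the path that satisfies (ii). By symmetry, we consider a type for which the forward path is on the left and the backward path satisfies (ii). Let $p_1<\dots<p_5$ be points of this type in an interval of length $1/100$, with gaps at least $\delta\geq\sqrt\varepsilon$. It suffices to bound $\delta^2/\varepsilon$. Note that $\varepsilon\leq\delta/400$.

Let $p$ be one of these points, and let $x(o)$ be the point in (ii). The backward path lies in $x(Q)$, and $P\subset x(P)$. Apply (c) to the interval on the backward side of $p$ at distances from $1/6$ to $1/5$. Some point of it is a definite distance from either $P$ or the backward path. In the second case, apply (b) to a point of that path above it. Either way we obtain a real $\zeta(p)$ on the backward side of $p$, with $1/8\leq|\zeta(p)-p|\leq1/4$ and $\dist(\zeta(p),P)\geq\kappa_D>0$.

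Suppose that the backward paths are on the left. Apply Lemma~\ref{periodic} to the two paths for $p_5$, in the coordinate $1/(p_5-z)$, with $T=1/2\varepsilon$, and put $\zeta=\zeta(p_5)$. Suppose instead that they are on the right. Use the coordinate $8(z-p_1)/(p_2-p_1)$, in which part of the forward path for $p_2$ crosses $[1,6]$ within $V(16\eta)$. Apply Lemma~\ref{periodic} to this part and to the backward path for $p_1$, with $T=8/(p_2-p_1)$, and put $\zeta=\zeta(p_1)$.

In both cases we obtain an orbit of a map $h$, contained in $P$, that passes over $\zeta$, $p_2$, $p_3$, and $p_4$. Where it passes $\zeta$ it has a point $u$ with $\Im u\geq\kappa_D/C$ and $|u-\zeta|\leq C\eta$. For $j=2,3,4$, follow the orbit from $u$ towards $p_j$. Lemma~\ref{trap}, applied with the backward path for $p_j$, shows that it reaches a point $u_j$ within $3\varepsilon$ of $p_j$.

Write $h(z)=(az+b)/(cz+d)$ and $q(z)=cz^2+(d-a)z-b$. The quantity $|q(z)|/\Im z=2\sinh\frac12\rho(z,h(z))$ is constant and nonzero along the orbit. Lagrange interpolation of $q$ at $u_2,u_3,u_4$ therefore gives $\Im u=O(\varepsilon/\delta^2)$, which is the required bound.
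\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{dim}}]
Take $o=i$ and $r=2^{-n}$. After rotating about $i$, it suffices to estimate the length of the set $E$ of points of $[0,1)$ whose Euclidean distances from $P$ and $Q$ are both less than $r$. Here $C$ denotes constants that depend only on $\F$.

For $p\in E$, choose a forward and a backward path from $o$ to within $r$ of $p$. For each of them and each $j\geq0$, let $z(j)$ be its last point that lies outside both sectors at $p$ and satisfies $|z-p|\geq2^{-j}$. This exists, because $o$ qualifies. Say that $j$, with $0<j<n$, is \emph{marked} if $|z(j)-p|<2^{1-j}$ for one of the two paths.

First consider points with few marks. Let $j<j'$ be consecutive members of the list formed by $0$, the marks, and $n$. Then $z(j)=z(j'-1)$ for each path. Suppose that $j'-j$ is large. By (a), after $z(j)$ each path runs within a single sector from $\{|\Re z-p|\geq2^{-j}/4L\}$ to $\{|\Re z-p|\leq4L2^{-j'}\}$. After scaling by $4L2^j$, the point $p$ is therefore $(16L^22^{j-j'},D)$-flat, for a fixed $D$. The earlier point in (ii) is $z(j)$ if $j$ is marked, and $o$ if $j=0$.

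By Lemma~\ref{flat}, the points of this kind in a dyadic interval of length $2^{-j}$ meet at most $C2^{(j'-j)/2}$ dyadic intervals of length $2^{-j'}$. This bound is trivial if $j'-j$ is not large. So the points with a prescribed set of $k$ marks have outer measure at most $C^{k+1}2^{-n/2}$. For a small enough $\beta>0$, summing over the sets of marks shows that the points with at most $\beta n$ marks have outer measure at most $C2^{-n/4}$.

Now consider points with many marks. Suppose that $j\leq n-C$ is marked for $p$, and let $J$ be the dyadic interval of length $2^{-j}$ that contains $p$. Applying (b) to $z(j)$ gives an interval $W_J$ of length $|J|/C$, within $C|J|$ of $J$, on which $|J|/C\leq\dist(\cdot,E)\leq C|J|$. Choose one $W_J$ for each member of the family $\mathcal J$ of dyadic intervals that arise in this way. The intervals $W_J$ have bounded overlap, so there is an integer $B$, independent of $n$, such that
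\[
\sum_{J\in\mathcal J,\,J\subset J_0}|J|\leq B|J_0|
\]
for every dyadic interval $J_0$. At most half of $J_0$ is covered by $2B$ or more of these intervals. By iteration, the points that lie in at least $2Bk$ members of $\mathcal J$ have measure at most $2^{-k}$. So the outer measure of the set of points with more than $\beta n$ marks also decays exponentially in $n$.
\end{proof}

\section{Proofs of Theorem~\ref{main} and Corollary~\ref{undistorted}}

We return to the disc, define $E_r$ using Euclidean distance, and take $c\leq1$ in Theorem~\ref{dim}.

\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
Each of (ii) to (v) implies that every composition sequence is escaping. For any generating set, this is equivalent to (i) \cite[Theorem~4.2]{JS}.

Assume (i). Then $\overline S$ contains no rotation about $o$, so the hypotheses of Theorem~\ref{length} hold for some $K$. That theorem gives (ii) and (iii). It also gives (iv), by Carleson's theorem \cite{Ca}: a sequence $(z_n)$ is interpolating if and only if it is hyperbolically separated and $\sup_m\sum_ne^{-\rho(z_m,z_n)}<\infty$.

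It remains to prove (v). By Lemmas~\ref{gap} and~\ref{arc}, neither limit set is $\T$, so Theorem~\ref{dim} applies. Put $z_n=F_n(0)$, $y_n=F_n^{-1}(0)$, $r_n=1-|z_n|$, and $p=\lim z_n$. Off $\T$ we have $F_n\to p$, by \eqref{basic} and reflection. If $\xi\in\T$ and $F_n(\xi)\not\to p$, then by \eqref{basic} there is an integer $B$ such that $|\xi-y_n|\leq Br_n$ infinitely often.

Fix $r=2^{-k}$, and consider the indices with $r/2<r_n\leq r$. As the points $z_n$ are separated, only $O(r^{-1/2})$ of these indices satisfy $|z_n-p|\leq\sqrt r$. For the others, \eqref{basic} shows that $y_n\in Q$ is within $2\sqrt r$ of $F_n^{-1}(p)\in\Lambda^+$. So the arc of length $r$ centred at $y_n/|y_n|$ lies in $E_{4\sqrt r}$. Hence, for fixed $B$, the discs $\{|\xi-y_n|\leq Br_n\}$ for all these indices are covered by $O(r^{c/2-1})$ discs of radius $r$. Summing over large $k$ shows that the exceptional set has dimension at most $1-c/2$.
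\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{undistorted}}]
Suppose that $\Lambda^+=\T$. Then $\Lambda^-$ is not a single point, because a Fuchsian group with a fixed boundary point is cyclic. By \cite[Theorem~15.2]{JS}, a finitely-generated semidiscrete semigroup with $|\Lambda^-|\neq1$ and $\Lambda^-\subset\Lambda^+$ is a group. (Here semidiscrete means that $I$ is not an accumulation point.) So $S$ is a subgroup of finite index, and the \v Svarc--Milnor lemma gives the result. The case $\Lambda^-=\T$ is the same.

Otherwise Theorem~\ref{dim} applies. Write $s=F_N$, where $F_1,\dots,F_N$ are distinct. We claim that some $F_n(0)$ is within a fixed distance $D$ of the midpoint $w$ of the geodesic from $0$ to $s(0)$. Choose $g\in\M$ with $g(w)=0$, put $z_n=gF_n(0)$ and $r_n=1-|z_n|$, and suppose that every $r_n$ is at most some small number $r$. The points $z_0$ and $z_N$ are opposite one another, and $|z_{n+1}-z_n|=O(r_n)$. So the indices for which $z_n$ is at least $1/2$ from both $z_0$ and $z_N$ satisfy $\sum r_n\geq1/C$.

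For these indices, \eqref{basic} puts $F_n^{-1}(w)$ within $4r_n$ of both $F_n^{-1}(0)\in Q$ and $F_n^{-1}s(0)\in P$. By cocompactness, the number of points $F_n^{-1}(w)$ in a hyperbolic disc of radius $1$ is bounded independently of $w$. Theorem~\ref{dim} therefore shows that $O(t^{c-1})$ of these indices have $t/2<r_n\leq t$. Hence $\sum r_n=O(r^c)$, so $r$ is bounded below. This proves the claim.

Writing $|s|=\rho(0,s(0))$, we conclude that $s=s_1s_2$, where $s_j\in S^1$ and $|s_j|\leq|s|/2+D$. Repeated bisection expresses $s$ as a product of $O(1+|s|)$ elements of the finite set $\{t\in S^1:|t|\leq2D+1\}$. This proves the first assertion. To decide whether a given element belongs to $S$, compare it with the finitely many products of the permitted length.
\end{proof}

\section{Proof of Theorem~\ref{sharp}}

\begin{proof}[Proof of (i)]
Choose increasing integers $k_j\geq j$ such that $\varphi(t)\geq2^jt$ for $t\leq2^{-k_j}$. At stage $j$, use $z/2$ until the multiplier is $2^{-k_j}$, and then use $z+1$ exactly $2^{k_j-j}$ times. During these translations $F_n(z)=2^{-k_j}z+b$ with $0\leq b\leq1$, so $2^{k_j}\leq\|F_n\|^2\leq3\cdot2^{k_j}$. Each stage contributes at least $1/3$ to the sum.
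\end{proof}

\begin{proof}[Proof of (ii)]
Let $X(z)=z+1$, $Y(z)=z/(z+1)$, $J=[0,+\infty]$, and $J^*=[-\infty,0]$. Call a positive word in $X$ and $Y$ \emph{balanced} if the two letters occur equally often. We first find many balanced words of small norm.

For almost every continued fraction, the denominators satisfy $n^{-1}\log q_n\to\lambda>0$, and the partial quotients eventually satisfy $b_n\leq n^2$ \cite[Section~4]{Bi}. A cylinder of order $n$ has length at most $q_n^{-2}$. So, given $\varepsilon>0$, for large even $n$ there are at least $\frac12e^{2(\lambda-\varepsilon)n}$ words $Y^{b_1}X^{b_2}\dotsb X^{b_n}$ of length at most $n^3$ and norm at most $2q_n\leq2e^{(\lambda+\varepsilon)n}$. A proportion at least $n^{-6}$ of them have the same letter counts. Multiply these in pairs, interchanging the letters in the second factor. For small $\varepsilon$ and large $n$, we obtain distinct balanced words $a_1,\dots,a_k$ of equal length and norm at most $B$, where $d'=\log k/\log B^2>d$. The intervals $a_j(J)$ lie in $(0,\infty)$ and have disjoint interiors. Number them from left to right.

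The preimage of $\mathrm{PSL}(2,\mathbb Z)$ in the universal cover of $\M$ is the three-strand braid group, whose standard generators are the lifts of $X$ and $Y^{-1}$ that have fixed points \cite[Section~10]{Mi}. The braids of exponent sum zero meet the centre trivially. So they project isomorphically to a Fuchsian group $\Gamma$, which thereby acts on the line that covers $\Rb$. The balanced words lie in $\Gamma$, and act on a lift of $J$ just as they act on $J$. The elements of $\Gamma$ that move the lift of $0$ strictly to the right form a semidiscrete inverse-free semigroup. For large $m$, this semigroup contains
\[
a_1,\qquad u=X^mY^m,\qquad c_j=(a_ju)^{-1}a_{j+1}\quad(j<k),\qquad c_k=(a_ku)^{-1}u.
\]
Let $\F$ consist of these maps. Then
\[
u=a_1\,uc_1\,uc_2\dotsb uc_k\quad\text{and}\quad a_k=a_1\,uc_1\dotsb uc_{k-1}.
\]
Substituting the first identity into itself gives, for each $N$, a word for $u$ whose partial products include every product of at most $N$ of the maps $a_j$. Now concatenate infinitely many copies of the word for $a_k$, expanding the first $u$ in each copy in this way. For any integers $N_j$, we obtain a composition sequence that passes through every $a_k^j$, and through every $a_k^ja_1a_{i_l}\dotsb a_{i_1}$ with $l\leq N_j$.

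Choose $i_1,i_2,\dotsc$ independently and uniformly, and let $\xi$ be the point common to the intervals $a_{i_1}^{-1}\dotsb a_{i_l}^{-1}(J^*)$. For fixed $l$, these $k^l$ intervals have disjoint interiors and spherical lengths at least $B^{-2l}$. So the law of $\xi$ gives mass $O(r^{d'})$ to arcs of length $r$, and every set of full measure has dimension at least $d'$.

Let $N_j$ grow so fast that, almost surely, for all large $j$ the block $1,k,\dots,k$ of length $j+1$ begins at one of the first $N_j$ places. Then $F_n(\xi)\in J^*$ infinitely often. However, $a_k^j(\xi)$ almost surely tends to the attracting fixed point of $a_k$, which lies in $(0,\infty)$. So $(F_n(\xi))$ almost surely diverges.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $a$ and $b$ freely generate a Schottky group, and put $c=a^{-1}b^{-1}a$. Then $a=b^Nac^N$ for every $N$; a relation of this kind appears in \cite[Section~7]{JS}. Let $S$ consist of the elements with positive exponent sum in $a$, together with the nonempty positive words in $b$ and $c$. This is a discrete semigroup that does not contain $I$.

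Put $x_k=a^{2k}$ for even $k$, and $x_k=ba^{2k}$ for odd $k$. Then $(x_k(i))$ has two accumulation points, and $x_k^{-1}x_{k+1}=as_k$, where $s_k\in S$. Concatenate the words $b^{N_k}ac^{N_k}s_k$, treating $s_k$ as one letter. If $N_k$ grows fast enough, then $\|f_n\|\leq K_n$ for large $n$.
\end{proof}

\begin{proof}[Proof of (iv)]
Define an automorphism of the free group on $a$ and $b$ by $\psi(a)=(aba)^{-1}$ and $\psi(b)=(ba)^{-1}$. It induces a matrix in $\mathrm{SL}(2,\mathbb Z)$ of trace $-3$. By the hyperbolisation theorem for punctured-torus bundles \cite{Ot}, the group obtained by adjoining $t$, with $t^{-1}xt=\psi(x)$, is a lattice in $\mathrm{PSL}(2,\mathbb C)$. No nonempty positive word in $a,b,t$ is the identity, so all their composition sequences escape.

The automorphism $\psi$ interchanges positive and negative words. So for even $k$ we can pass from $t^k$ through $at^k$, $at^{k+1}$, and $t^{k+1}$ to $t^{k+2}$, using the positive words $\psi^k(a)$, $t$, $\psi^{k+1}(a)^{-1}$, and $t$. The resulting composition sequence accumulates at a fixed point $\alpha$ of $t$ and at $a(\alpha)$. These points differ, because $a$ and $t$ generate the lattice as a group.
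\end{proof}

\begin{proof}[Proof of (v)]
Call the two maps $f$ and $g$. Both take $\HH$ and $\Omega=\mathbb C\setminus(-\infty,0]$ into themselves, and both are increasing homeomorphisms of $(0,\infty)$. For $0<\arg z\leq\pi/2$ we have $|z|/4\leq|g(z)|\leq|z|/2$ and $\arg g(z)<\arg z$. For any word $F$, it follows that $Ff^m(i)\to\infty$ and $Fg^m(i)\to0$. Alternating long blocks therefore gives a divergent orbit.

Suppose that some subsequence $(F_{n_k}(i))$ stays in a compact subset of $\HH$. We may assume that $(F_{n_k})$ converges on $\Omega$. The limit is real on $(0,\infty)$ but not at $i$, so it is nonconstant, and strictly increasing on $(0,\infty)$. Write $F_{n_{k+1}}=F_{n_k}s_k$. Then $s_k(x)\to x$ for $x>0$, so $s_k(i)\to i$ by Vitali's theorem. However, if a nonempty word $s$ satisfies $|s(i)|<2$, then in evaluating $s(i)$ we apply $g$ at some point with $1\leq|z|\leq8$. By compactness, $\arg s(i)$ is then bounded away from $\pi/2$. This is a contradiction.
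\end{proof}

\section{Concluding remarks}

Orientation also matters in Theorem~\ref{main}. The isometries $z+1$ and $-\overline z/2$ of $\HH$ generate a semigroup whose closure does not contain $I$, yet one of their composition sequences sweeps back and forth across $[0,1]$ at the heights $2^{-k}$.

We leave two quantitative questions open. The set $\{z+1/K\}$ shows that $A\geq1$ in Theorem~\ref{length}, but we have not determined the best exponent. Also, statement (c) in Section~\ref{intersection} was proved by compactness, so the constants in Theorem~\ref{dim} and Corollary~\ref{undistorted} are not explicit. It would be interesting to know whether the dimension $d$ in Theorem~\ref{main} can be bounded away from $1$ in terms of $K$ alone.

\end{document}
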